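\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\tr}{\operatorname{trace}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\proof}{\noindent{\bf Proof:\ }}
\newcommand{\remark}{\noindent{\bf Remark:\ }}
\newcommand{\remarks}{\noindent{\bf Remarks:\ }}
\newcommand{\qed}{\hspace*{\fill}$\Box$\medskip}

\begin{document}

\begin{center}
{\LARGE\bf A Dimension-Free Slicing Inequality and the\\[2mm]
Dichotomy for Log-Concave Measures\\[2mm] on Wiener Space}
\end{center}
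\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{0.5cm}
\noindent{\bf Abstract}--
{\footnotesize Let $D(\nu)$ be the entropy of a log-concave probability $\nu$
relative to the Gaussian measure with the same mean and covariance. We prove
that, for any two log-concave probabilities and in any dimension,
$|\sqrt{D(\nu_0)}-\sqrt{D(\nu_1)}|^2$ is at most a universal multiple of
$-\log\int\sqrt{d\nu_0\,d\nu_1}$. This strengthens the slicing theorem to a
statement which remains meaningful in infinite dimensions. It implies that a
log-concave measure on an abstract Wiener space is either singular or has
finite entropy, and that the isotropic constant of convex bodies has a modulus
of continuity independent of the dimension.}

\section{Introduction}
Two Gaussian measures on an infinite dimensional space are either mutually
singular or equivalent, and in the second case their relative entropy is
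finite. This is the theorem of Feldman and H\'ajek. On $\R^n$ the log-concave
measures obey a similar alternative, due to Borell \cite{Bor}: such a measure
either lives on a hyperplane or has a log-concave density. It is natural to ask
whether the two statements have a common extension to a Wiener space
$(W,H,\mu)$. Feyel and \"Ust\"unel \cite{FU} have defined the functionals which
should serve there as log-concave densities, namely the $1$-log-concave ones,
and have extended Pr\'ekopa's theorem to them. In their theory the density is
given in advance. To show that a log-concave measure \emph{has} a density as
soon as it is not singular, we shall bound its entropy by its overlap with
$\mu$, with constants which do not depend on the dimension.

Write $D(\nu)$ for the entropy of $\nu$ relative to the Gaussian measure with
the same mean and covariance, and $B(\nu,\rho)=-\log\int\sqrt{d\nu\,d\rho}$ for
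the Bhattacharyya distance. Bourgain's slicing problem amounts to the bound
$D(\nu)\le Cn$ for log-concave densities on $\R^n$ (cf.\ \cite{BM1}). It has
been solved by Klartag and Lehec \cite{KL1}, using an estimate of Guan
\cite{Gu}. This bound says nothing when $n=\infty$. The comparisons of entropy
with weaker distances given in \cite{MM} also depend on $n$. The main result of
this paper, Theorem \ref{main}, is the inequality
$$
\left|\sqrt{D(\nu_0)}-\sqrt{D(\nu_1)}\right|\le C\sqrt{B(\nu_0,\nu_1)}
$$
for arbitrary log-concave $\nu_0,\nu_1$, with a universal $C$. In particular
$D(\nu)\le C^2B(\nu,\gamma)$ for \emph{every} Gaussian $\gamma$, so that the
dimension in the slicing theorem can be replaced by the distance to the
Gaussian measures. From this we derive the dichotomy on Wiener space, the
uniform continuity of the isotropic constant and a dimension-free bound for the
variance of the log-likelihood.

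We use the slicing theorem, in Lemma \ref{large}, and do not reprove it. The
remaining tools come from optimal transport. The use of the Jacobian in entropy
inequalities goes back to Talagrand \cite{Ta} and Cordero-Erausquin \cite{CE}.
Differentiating the Monge-Amp\`ere equation twice is the method of Caffarelli
\cite{Caf}, developed in integrated form in \cite{Ko,KK}. Chen and Klartag
\cite{CK} use it for the thin shell problem, and Kipp and Milman \cite{KM} use
a Gaussian variant for slicing (cf.\ also \cite{Mi}). Here we need versions of
such estimates whose right hand sides are $B$ and the entropy, instead of $n$.

\section{Preliminaries}
We denote by $\mu_n$ the standard Gaussian measure on $\R^n$, by $E$ the
corresponding expectation and by $P_t$ the Ornstein-Uhlenbeck semigroup. The
symbol $|\cdot|$ stands for the Euclidean or the Hilbert-Schmidt norm. We shall
use the Poincar\'e inequality $\Var f\le E|\nabla f|^2$ and the identity
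\begin{equation}\label{cov}
\Cov(f,g)=\int_0^\infty e^{-t}E\,(P_t\nabla f,\nabla g)\,dt\,,
\end{equation}
both valid for functions in the Gaussian Sobolev space of order one
(cf.\ \cite{Bog}).

The relative entropy of two probabilities is
$\Ent(\nu|\rho)=\int\log(d\nu/d\rho)\,d\nu$ if $\nu\ll\rho$, and $\infty$
otherwise. The quantity $B(\nu,\rho)$ is finite exactly when $\nu$ and $\rho$
are not mutually singular, and Jensen's inequality gives
\begin{equation}\label{jensen}
2B(\nu,\rho)\le\Ent(\nu|\rho)\,.
\end{equation}
Neither $B$ nor $\Ent$ increases when both measures are replaced by their
images under the same map. The relative entropy is the increasing limit of the
relative entropies along any generating filtration.

A Borel probability $\nu$ on a separable Banach space is log-concave if
$\nu(tA+(1-t)A')\ge\nu(A)^t\nu(A')^{1-t}$ for all compact $A,A'$ and $0<t<1$.
This property passes to continuous linear images. On $\R^n$, a measure which is
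not carried by a hyperplane is log-concave if and only if it has a log-concave
density \cite{Bor}, and we then call it \emph{non-degenerate}. For such a $\nu$,
let $\gamma_\nu$ be the Gaussian measure with the same mean and covariance, and
set
$$
D(\nu)=\Ent(\nu|\gamma_\nu)\,.
$$
This number is invariant under the invertible affine maps. If $\gamma$ is a
non-degenerate Gaussian, then $\log(d\gamma_\nu/d\gamma)$ is a polynomial of
degree at most two, hence
\begin{equation}\label{pyth}
\Ent(\nu|\gamma)=D(\nu)+\Ent(\gamma_\nu|\gamma)\,.
\end{equation}
In particular, if $\nu^\circ$ is the centered translate of $\nu$ and
$A=\Cov\nu$, then
\begin{equation}\label{pyth2}
\Ent(\nu^\circ|\mu_n)=D(\nu)+\tfrac12\tr(A-I-\log A)\,.
\end{equation}
We use the slicing theorem \cite{KL1} in its functional form: there is a
universal $L\ge1$ such that any log-concave probability density $f$ on $\R^k$
with covariance $A$ satisfies
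\begin{equation}\label{slicing}
\|f\|_\infty\le L^k(\det A)^{-1/2}\,.
\end{equation}

We call a probability $\nu=e^{-V}dx$ \emph{regular} if $V$ is smooth and
$\eps I\le\nabla^2V\le\eps^{-1}I$ for some $\eps>0$. Let $T=\nabla\varphi$, with
$\varphi$ convex, be the Brenier map from $\mu_n$ to a regular $\nu$. It is a
smooth diffeomorphism (cf.\ \cite{CF}). The contraction theorem \cite{Caf},
applied to $T$ and to $T^{-1}$, shows that $N=\nabla^2\varphi$ satisfies
$\eps^{1/2}I\le N\le\eps^{-1/2}I$. We call $N$ the \emph{Jacobian field} of
$\nu$. The change of variables formula reads
\begin{equation}\label{MA}
V(T(x))=\tfrac12|x|^2+\tfrac n2\log2\pi+\log\det N(x)\,.
\end{equation}
Since $E\,(T,x)=E\tr N$, it follows that
\begin{align}
\Ent(\nu|\mu_n)&=\tfrac12E|T|^2-\tfrac n2-E\log\det N\label{ent1}\\
&=\tfrac12E|T-x|^2+E\tr(N-I-\log N)\,.\label{ent2}
\end{align}

\section{The Jacobian field and its properties}
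We first show that two log-concave measures which overlap have close Jacobian
fields. The point is to transport $\mu_n$ also to their geometric mean, so that
three Jacobians can be compared at the same point.

\begin{lemma}\label{jac}
Let $\nu_0,\nu_1$ be regular, with Jacobian fields $N_0,N_1$. Put
$$
\bar N=\tfrac12(N_0+N_1)\,,\qquad
X=\tfrac12\bar N^{-1/2}(N_1-N_0)\bar N^{-1/2}\,.
$$
Then $-I<X<I$ and
\begin{equation}\label{X}
E|X|^2\le-E\tr\log(I-X^2)\le2B(\nu_0,\nu_1)\,.
\end{equation}
\end{lemma}
\proof
Write $\nu_i=e^{-V_i}dx$, $B=B(\nu_0,\nu_1)$ and $U=\frac12(V_0+V_1)-B$. Then
$e^{-U}dx$ is a regular probability. Denote by $S$ its Brenier map, by $M$ its
Jacobian field, and by $T_i$ the Brenier map of $\nu_i$. The map
$S\circ T_i^{-1}$ is smooth and Lipschitz, so an integration by parts with
respect to $\nu_i$ gives
$$
E\,(\nabla V_i(T_i),S-T_i)=E\tr(MN_i^{-1})-n\,.
$$
Hence, by the convexity of $V_i$,
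$$
E\,V_i(S)\ge E\,V_i(T_i)+E\tr(MN_i^{-1})-n\,.
$$
We average over $i=0,1$, subtract $E\,U(S)$ and apply (\ref{MA}) to the three
measures. With $K=\frac12(N_0^{-1}+N_1^{-1})$ this yields
$$
B\ge E\left[\tfrac12\log\det(N_0N_1)-\log\det M+\tr(MK)-n\right]\,.
$$
The eigenvalues of $MK$ are positive, so $\tr(MK)-n\ge\log\det M+\log\det K$.
As $K=N_0^{-1}\bar NN_1^{-1}$, we obtain
$$
B\ge E\left[\log\det\bar N-\tfrac12\log\det(N_0N_1)\right]\,.
$$
Finally $N_0=\bar N^{1/2}(I-X)\bar N^{1/2}$ and
$N_1=\bar N^{1/2}(I+X)\bar N^{1/2}$. Thus $-I<X<I$, and the last expectation
equals $-\frac12E\tr\log(I-X^2)$.
\qed

Inequality (\ref{X}) controls only the relative difference of the two fields,
so we also need to control their large eigenvalues. This requires two lemmas.
For a smooth function $\zeta$ we write
$\zeta[\la,\la']=(\zeta(\la)-\zeta(\la'))/(\la-\la')$ and
$\zeta[\la,\la]=\zeta'(\la)$. At a given point, $\la_1,\dots,\la_n$ denote the
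eigenvalues of $N$ and $\varphi_{ijk}$ the third derivatives of $\varphi$ in a
corresponding orthonormal eigenbasis. In this basis
\begin{equation}\label{DK}
(\partial_k\,\zeta(N))_{ij}=\zeta[\la_i,\la_j]\,\varphi_{ijk}\,.
\end{equation}

\begin{lemma}\label{energy}
If $\nu$ is regular and $\zeta\ge0$ is smooth on $(0,\infty)$, then
$E|\nabla N|^2<\infty$ and
\begin{equation}\label{en}
E\sum_{i,j,k}\varphi_{ijk}^2\left(\frac{\zeta[\la_i,\la_j]}{\la_k}
+\frac{\zeta(\la_k)}{\la_i\la_j}\right)\le E\tr\zeta(N)\,.
\end{equation}
\end{lemma}
\proof
Let ${\cal L}f=\tr(N^{-1}\nabla^2f)-(\nabla V(T),\nabla f)$. Differentiating
(\ref{MA}) once, we find
$\sum_i[\partial_i(N^{-1})_{ij}-x_i(N^{-1})_{ij}]=-(\partial_jV)(T)$. Hence
$$
E[g\,{\cal L}f]=-E\,(N^{-1}\nabla f,\nabla g)
$$
for smooth $f,g$ with $g$ of compact support. A second differentiation gives
$$
{\cal L}N=Q+N\,\nabla^2V(T)\,N-I\ \ge\ Q-I\,,
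$$
where $Q_{kl}=\tr(N^{-1}\partial_kN\,N^{-1}\partial_lN)$ is a Gram matrix, so
that $Q\ge0$.

Put $Z=\zeta(N)\ge0$ and
$J=\sum_{k,l}(N^{-1})_{kl}\tr(\partial_kZ\,\partial_lN)+\tr(ZQ)$. By
(\ref{DK}), $J$ is the integrand on the left of (\ref{en}). Let
$\chi_r(x)=\chi(x/r)$, $r\ge1$, where $0\le\chi\le1$ is smooth, of compact
support and equal to one near the origin. Pairing the inequality for
${\cal L}N$ with $\chi_r^2Z$ and integrating by parts, we get
$$
E[\chi_r^2J]\le E\tr Z+\frac cr\,E[\chi_r|\nabla N|]\,,
$$
where $c$ does not depend on $r$. For $\zeta(\la)=\la$ we have
$J\ge\eps^{1/2}|\nabla N|^2$. Thus $E[\chi_r^2|\nabla N|^2]$ is bounded in $r$,
and $E|\nabla N|^2<\infty$. For general $\zeta$, $|J|$ is bounded by a multiple
of $|\nabla N|^2$, and we may let $r\to\infty$.
\qed

\begin{lemma}\label{three}
Let $a>0$ and let $g,\zeta$ be smooth on $(0,\infty)$. Assume that $g=0$ on
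$(0,a]$ and $0\le g'(\la)\le2\la$. Assume also that $\zeta$ is non-decreasing,
that $0\le\zeta(\la)\le\la^4$, and that $\zeta(\la)=\la^4$ for $\la\ge a$. Then,
for all $\la_1,\la_2,\la_3>0$,
$$
\sum g[\la_i,\la_j]^2\le\frac{12}{13}\sum
\left(\frac{\zeta[\la_i,\la_j]}{\la_k}+\frac{\zeta(\la_k)}{\la_i\la_j}\right),
$$
where $(i,j,k)$ runs over the cyclic permutations of $(1,2,3)$.
\end{lemma}
\proof
All the terms on the right are non-negative. We may suppose that
$\la_1\ge\la_2\ge\la_3$ and that $\la_1>a$, since otherwise the left side
vanishes. Put $s_k=\la_i+\la_j$ and let ${\cal K}$ be the set of those $k$ for
which $\max(\la_i,\la_j)>a$. It is either $\{2,3\}$ or $\{1,2,3\}$. The left
side is at most
$$
\Sigma=\sum_{k\in{\cal K}}s_k^2\le12\la_1^2\,.
$$
For $k\in{\cal K}$, $\zeta[\la_i,\la_j]$ is at least the divided difference of
$\la^4$, which is $s_k(\la_i^2+\la_j^2)\ge s_k^3/2$. Consequently
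$$
\frac{\zeta[\la_i,\la_j]}{\la_k}\ge\frac{s_k^3}{2\la_k}
\ge s_k^2+s_k(s_k-2\la_k)\,.
$$
The last terms have a non-negative sum over ${\cal K}$, because
\begin{align*}
\sum_{k=2,3}s_k(s_k-2\la_k)&=2\la_1^2+\la_2^2+\la_3^2-4\la_2\la_3\,,\\
\sum_{k=1,2,3}s_k(s_k-2\la_k)&=(\la_1-\la_2)^2+(\la_2-\la_3)^2+(\la_1-\la_3)^2\,.
\end{align*}
Moreover $\zeta(\la_1)/(\la_2\la_3)\ge\la_1^2\ge\Sigma/12$. Hence the sum on the
right of the claimed inequality is at least $\frac{13}{12}\Sigma$.
\qed

The constant $12/13$ is smaller than one, and this is what makes the following
estimate possible:

\begin{prop}\label{four}
Let $\nu$ be regular with $\Cov\nu\le\sigma^2I$, $\sigma\ge1$. Then
$$
E\tr\left[(N-I)^2+(N-I)^4\right]\le C_1\sigma^4\,\Ent(\nu|\mu_n)\,,
$$
where $C_1$ is universal.
\end{prop}
\proof
Fix a smooth non-decreasing function $\theta$, equal to zero on $(-\infty,1]$
and to one on $[2,\infty)$. Set
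$$
a=26\sigma\,,\qquad\zeta(\la)=\la^4\theta(\la/2)\,,\qquad
g(\la)=\int_0^\la2t\,\theta(t/a)\,dt\,,\qquad G=g(N)\,.
$$
These functions satisfy the hypothesis of Lemma \ref{three}. Since
$\varphi_{ijk}$ is symmetric in its three indices, that lemma together with
(\ref{DK}) and (\ref{en}) gives
\begin{equation}\label{gradG}
E|\nabla G|^2=E\sum_{i,j,k}\varphi_{ijk}^2\,g[\la_i,\la_j]^2
\le\frac{12}{13}\,E\tr\zeta(N)\,.
\end{equation}

Next we show that $\bar G=E[G]$ is small. For a unit vector $e$ we have
$E\,(Ne,e)=\Cov((T,e),(x,e))\le\sigma$. Let $\Pi$ be the spectral projection of
$N$ corresponding to $(a,\infty)$. Then $\Pi\le N/a$, so $E[\Pi]\le I/26$. As
$G=G\Pi$,
$$
|\bar G|^4=\left(E\tr(G\,\Pi\bar G)\right)^2
\le E|G|^2\;\tr(\bar G\,E[\Pi]\,\bar G)\le\frac1{26}\,E|G|^2\,|\bar G|^2\,.
$$
The Poincar\'e inequality, applied to the entries of $G$, now gives
$\frac{25}{26}E|G|^2\le E|\nabla G|^2$. By (\ref{gradG}),
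\begin{equation}\label{G2}
E|G|^2\le\frac{24}{25}\,E\tr\zeta(N)\,.
\end{equation}

Let $y_p=E\sum_{\la_i>2}\la_i^p$. We have $E\tr\zeta(N)\le y_4$. Since
$g(\la)\ge(\la^2-4a^2)_+$, we also have $g(\la)^2\ge\la^4-8a^2\la^2$. Thus
(\ref{G2}) implies
$$
y_4\le200a^2y_2\le200a^2\sqrt{y_0y_4}\,,
$$
that is, $y_4\le(200a^2)^2y_0$. Finally
$\la-1-\log\la\ge\frac14\min((\la-1)^2,1)$ for all $\la>0$, so (\ref{ent2})
shows that
$$
y_0+E\sum_{\la_i\le2}(\la_i-1)^2\le4\Ent(\nu|\mu_n)\,.
$$
The claim follows, since $(\la-1)^2+(\la-1)^4$ is at most $2(\la-1)^2$ for
$0<\la\le2$ and at most $2\la^4$ for $\la>2$.
\qed

\section{The dimension-free slicing inequality}
We begin with the measures whose covariances are bounded.

\begin{prop}\label{bounded}
Let $\nu_0,\nu_1$ be non-degenerate log-concave probabilities on $\R^n$ with
$\Cov\nu_i\le\sigma^2I$, $\sigma\ge1$. Then, with a universal $C_2$,
$$
\left|\sqrt{\Ent(\nu_1^\circ|\mu_n)}-\sqrt{\Ent(\nu_0^\circ|\mu_n)}\right|
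\le C_2\sigma^2\sqrt{B(\nu_0,\nu_1)}\,.
$$
\end{prop}
\proof
Write $h_i=\Ent(\nu_i^\circ|\mu_n)$ and $B=B(\nu_0,\nu_1)$, which we may suppose
finite. Assume first that both measures are regular, and keep the notation of
Lemma \ref{jac}. The Brenier map of $\nu_i^\circ$ is $T_i^\circ=T_i-E[T_i]$, and
its Jacobian field is still $N_i$. The maps $A\mapsto\tr A^2$ and
$A\mapsto\tr A^4$ are convex on the symmetric matrices, so Proposition
\ref{four} gives
\begin{equation}\label{m}
m:=E\tr\left[(\bar N-I)^2+(\bar N-I)^4\right]
\le\tfrac12C_1\sigma^4(h_0+h_1)\,.
\end{equation}

Put $u=T_1^\circ-T_0^\circ$ and $v=\frac12(T_0^\circ+T_1^\circ)-x$. These maps
are centered, $\nabla u=2\bar N^{1/2}X\bar N^{1/2}$ and $\nabla v=\bar N-I$.
From (\ref{ent1}) and from $E\,(x,u)=2E\tr(\bar NX)$ we obtain
\begin{equation}\label{split}
\begin{split}
h_1-h_0={}&E\,(v,u)+2E\tr((\bar N-I)X)\\
&-E\tr\left[\log(I+X)-\log(I-X)-2X\right]\,.
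\end{split}
\end{equation}
For $|t|<1$, a comparison of the power series shows that
$|\log\frac{1+t}{1-t}-2t|\le-\log(1-t^2)$. Hence, by (\ref{X}), the last term of
(\ref{split}) has absolute value at most $2B$. By (\ref{X}) again, the second
has absolute value at most $2\sqrt{2mB}$.

To estimate the first term, let $Y=\int_0^\infty e^{-t}P_t(\bar N-I)\,dt$. The
identity (\ref{cov}) gives
$$
E\,(v,u)=2E\tr\left(\bar N^{1/2}Y\bar N^{1/2}X\right)\,.
$$
Pointwise,
\begin{align*}
|\bar N^{1/2}Y\bar N^{1/2}|^2=\tr(\bar NY\bar NY)&\le|\bar NY|^2
\le2|Y|^2+2\tr\left((\bar N-I)^2Y^2\right)\\
&\le2\tr Y^2+\tr Y^4+\tr(\bar N-I)^4\,.
\end{align*}
By Jensen's inequality, $E\tr Y^p\le E\tr(\bar N-I)^p$ for $p=2,4$. The
expectation of the last line is therefore at most $2m$, and
$|E\,(v,u)|\le4\sqrt{mB}$.

Altogether $|h_1-h_0|\le7\sqrt{mB}+2B$. Let $d=|\sqrt{h_1}-\sqrt{h_0}|$ and
suppose that $d>0$. Dividing by $\sqrt{h_0}+\sqrt{h_1}\ge d$ and using
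(\ref{m}), we get
$$
d\le5\sqrt{C_1}\,\sigma^2\sqrt B+2B/d\,.
$$
Hence $d\le(5\sqrt{C_1}\,\sigma^2+\sqrt2)\sqrt B$.

In the general case, convolve the density $f_i$ of $\nu_i$ with the centered
Gaussian density of covariance $\eps I$, multiply by $e^{-\eps|x|^2/2}$ and
normalize. By Pr\'ekopa's theorem, the Hessian of the new potential lies between
$\eps I$ and $(\eps+\eps^{-1})I$, so the new measure is regular. A log-concave
density is bounded by a function of the form $c'e^{-c|x|}$. The new densities
obey a bound of the same form, uniformly for $\eps\le1$, and converge to $f_i$
almost everywhere as $\eps\to0$. By dominated convergence, the means, the
covariances, the entropies and $B$ all converge. For small $\eps$ the
covariances are at most $4\sigma^2I$, and the inequality passes to the limit.
\qed

To remove the hypothesis on the covariances we shall contract the directions of
large variance. The next lemma bounds the cost of this operation.

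\begin{lemma}\label{large}
There is a universal $\sigma\ge1$ with the following property. Let
$\nu_0,\nu_1$ be non-degenerate log-concave probabilities on $\R^n$ with
$\Cov\nu_0=I$, and let $\alpha_1,\dots,\alpha_n$ be the eigenvalues of
$\Cov\nu_1$. Then
$$
\sum_{\alpha_j>\sigma^2}\log\alpha_j\le8B(\nu_0,\nu_1)\,.
$$
\end{lemma}
\proof
Put $c=2(2\pi e)^{1/4}L^{1/2}$ and $\sigma=c^4$. Let $F$ be the span of the
eigenvectors with $\alpha_j>\sigma^2$, and suppose that $k=\dim F\ge1$. Denote
by $f_0,f_1$ the densities of the orthogonal projections of $\nu_0,\nu_1$ on
$F$.

Integrating the inequality $\sqrt{f_0(x)f_0(y)}\le f_0((x+y)/2)$ in $x$, we find
$\|f_0\|_\infty^{1/2}\int\sqrt{f_0}\le2^k$. Since the Gaussian density maximizes
the differential entropy for a given covariance,
$\|f_0\|_\infty\ge(2\pi e)^{-k/2}$. Applying (\ref{slicing}) to $f_1$, we obtain
$$
e^{-B(\nu_0,\nu_1)}\le\int_F\sqrt{f_0f_1}
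\le\|f_1\|_\infty^{1/2}\int_F\sqrt{f_0}
\le\prod_{\alpha_j>\sigma^2}c\,\alpha_j^{-1/4}
\le\prod_{\alpha_j>\sigma^2}\alpha_j^{-1/8}\,.
$$
\qed

We can now prove the main result:

\begin{thm}\label{main}
There is a universal constant $C$ such that, for any $n$ and any non-degenerate
log-concave probabilities $\nu_0,\nu_1$ on $\R^n$,
\begin{equation}\label{lip}
\left|\sqrt{D(\nu_1)}-\sqrt{D(\nu_0)}\right|\le C\sqrt{B(\nu_0,\nu_1)}\,.
\end{equation}
\end{thm}
\proof
Both sides are unchanged when the same invertible linear map is applied to the
two measures. We may therefore suppose that $\Cov\nu_0=I$ and that $\Cov\nu_1$
is diagonal, with entries $\alpha_j$. Take $\sigma$ from Lemma \ref{large}. Let
$\Lambda$ be the diagonal matrix whose $j$-th entry is $\alpha_j^{-1/2}$ if
$\alpha_j>\sigma^2$ and one otherwise. The images $\rho_i$ of $\nu_i$ under
$\Lambda$ have covariances at most $\sigma^2I$, and
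$B(\rho_0,\rho_1)=B(\nu_0,\nu_1)=:B$. By (\ref{pyth2}) and Lemma \ref{large},
\begin{align*}
\Ent(\rho_1^\circ|\mu_n)&\ge D(\nu_1)\,,\\
\Ent(\rho_0^\circ|\mu_n)&=D(\nu_0)+\tfrac12\sum_{\alpha_j>\sigma^2}
\left(\alpha_j^{-1}-1+\log\alpha_j\right)\le D(\nu_0)+4B\,.
\end{align*}
Proposition \ref{bounded} now gives
$\sqrt{D(\nu_1)}\le\sqrt{D(\nu_0)}+(2+C_2\sigma^2)\sqrt B$. It remains to
exchange the roles of $\nu_0$ and $\nu_1$.
\qed

From now on $C$ denotes the constant of Theorem \ref{main}. Taking a Gaussian
measure for $\nu_0$, and using (\ref{jensen}) for the lower bound, we obtain

\begin{cor}\label{gauss}
For any non-degenerate log-concave probability $\nu$ on $\R^n$,
$$
2\inf_\gamma B(\nu,\gamma)\le D(\nu)\le C^2\inf_\gamma B(\nu,\gamma)\,,
$$
where $\gamma$ runs over all the non-degenerate Gaussian measures.
\end{cor}

\remarks
\begin{itemize}
\item The lower bound shows that (\ref{lip}) has the right order both for small
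and for large $B$. We have made no attempt to optimize $C$.
\item If $\nu$ is uniform on a convex body, the existence of an $M$-ellipsoid
means that $\inf_\gamma B(\nu,\gamma)$ is at most a universal multiple of $n$.
In this sense the corollary contains the slicing theorem.
\item If $\nu$ is centered with covariance $I$, and $d$ is the supremum of
$|\nu(A)-\mu_n(A)|$ over the Borel sets, then $e^{-B(\nu,\mu_n)}\ge1-d$. Hence
$$
\Ent(\nu|\mu_n)\le-C^2\log(1-d)\,.
$$
For such measures, Gaussian approximation in total variation and in entropy are
thus equivalent, however fast the dimension grows.
\end{itemize}

\section{Log-concave measures on Wiener space}
Let $(W,H,\mu)$ be an abstract Wiener space, where $W$ is a separable Banach
space. In this section $E$ is the expectation with respect to $\mu$, and
$\delta h$ is the Wiener integral of $h\in H$. Applying the Gram-Schmidt
procedure to a countable separating subset of $W^*$, we get an orthonormal basis
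$(e_i)\subset W^*$ of $H$ which separates the points of $W$. Let
$\pi_n=(\delta e_1,\dots,\delta e_n)$ and $\pi=(\delta e_i)_{i\ge1}$. The
continuous injection $\pi$ is a Borel isomorphism of $W$ onto a Borel subset of
$\R^\NN$. In particular the sigma algebras $V_n=\sigma(\pi_n)$ generate the
Borel sigma algebra of $W$.

\begin{defn}
For a log-concave probability $\nu$ on $W$ we set $D(\nu)=\sup_nD(\pi_n\nu)$,
where $D(\pi_n\nu)=\infty$ if the image $\pi_n\nu$ is degenerate.
\end{defn}

Since $B(\pi_n\nu_0,\pi_n\nu_1)\le B(\nu_0,\nu_1)$, Theorem \ref{main} extends at
once. For any two log-concave probabilities on $W$ we have, in $[0,\infty]$,
\begin{equation}\label{lipW}
\sqrt{D(\nu_1)}\le\sqrt{D(\nu_0)}+C\sqrt{B(\nu_0,\nu_1)}\,.
\end{equation}
Indeed, if the right side is finite, then $\pi_n\nu_0$ has a density and
$\pi_n\nu_1$ is not singular to it, so that $\pi_n\nu_1$ is non-degenerate too.

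According to \cite[Theorem 5.1]{FU}, a Wiener functional $G\ge0$ is
$1$-log-concave if and only if, for all $h,k\in H$ and $0<t<1$, almost surely
\begin{equation}\label{1lc}
G(w+th+(1-t)k)\ge e^{-\frac12t(1-t)|h-k|_H^2}\,G(w+h)^t\,G(w+k)^{1-t}\,.
\end{equation}
The following theorem shows that these functionals describe all the log-concave
measures which are not singular.

\begin{thm}\label{dicho}
For a log-concave probability $\nu$ on $W$, the following are equivalent:
\begin{enumerate}
\item $\nu$ and $\mu$ are not mutually singular,
\item $\nu\ll\mu$ and $\Ent(\nu|\mu)<\infty$,
\item $d\nu=G\,d\mu$, where $G$ is $1$-log-concave.
\end{enumerate}
In this case there is a Gaussian measure $\gamma_\nu$ on $W$, equivalent to
$\mu$, with the same mean and covariance as $\nu$, and
\begin{equation}\label{quant}
\Ent(\nu|\mu)-\Ent(\gamma_\nu|\mu)=\Ent(\nu|\gamma_\nu)
\le-C^2\log E\left[\sqrt G\,\right]\,.
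\end{equation}
\end{thm}
\proof
Assume the first property. Since $D(\mu)=0$, (\ref{lipW}) gives
$D(\nu)\le C^2B(\nu,\mu)<\infty$. The Gaussian measures $\gamma_{\pi_n\nu}$ form
a consistent family, hence they define a Gaussian measure $\Gamma$ on $\R^\NN$,
and
$$
\Ent(\pi\nu|\Gamma)=\sup_nD(\pi_n\nu)=D(\nu)<\infty\,.
$$
In particular $\pi\nu\ll\Gamma$. If $\Gamma$ were singular to $\pi\mu$, so would
be $\pi\nu$, contrary to the hypothesis. By the Feldman-H\'ajek theorem
(cf.\ \cite{Bog}), $\Gamma$ is equivalent to $\pi\mu$ and
$\Ent(\Gamma|\pi\mu)<\infty$. Letting $n\to\infty$ in (\ref{pyth}), we get
$$
\Ent(\nu|\mu)=D(\nu)+\Ent(\Gamma|\pi\mu)<\infty\,,
$$
which is the second property.

Moreover $\Gamma=\pi\gamma_\nu$ for a probability $\gamma_\nu$ on $W$ equivalent
to $\mu$. Any element of $W^*$ is a limit of linear combinations of the
$\delta e_i$ in $\mu$-probability, hence also in probability for $\nu$ and for
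$\gamma_\nu$. Therefore $\gamma_\nu$ is Gaussian. For linear functionals under a
log-concave measure, convergence in probability implies convergence in $L^2$, by
Borell's lemma \cite{Bor}. Thus $\nu$ and $\gamma_\nu$ have the same mean and
covariance, and (\ref{quant}) is proved.

Assume now the second property and let $G=d\nu/d\mu$. Then
$E[G|V_n]=g_n\circ\pi_n$, where $g_n(x)e^{-|x|^2/2}$ is log-concave on $\R^n$.
Since $|\pi_n(h-k)|\le|h-k|_H$, the functional $E[G|V_n]$ satisfies (\ref{1lc}).
By the martingale convergence theorem and the Cameron-Martin theorem, so does
$G$. Finally the third property obviously implies the first.
\qed

\begin{cor}
Let $G$ be a $1$-log-concave Wiener functional with $E[G]=1$. Then
$E[G\log G]<\infty$. If moreover $E[G\,\delta h]=0$ and
$E[G\,(\delta h)^2]=|h|_H^2$ for all $h\in H$, then
$$
-2\log E\left[\sqrt G\,\right]\le E[G\log G]
\le-C^2\log E\left[\sqrt G\,\right]\,.
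$$
\end{cor}
\proof
Let $d\nu=G\,d\mu$. By \cite[Proposition 5.1]{FU}, each $E[G|V_n]$ is
$1$-log-concave, which means that $\pi_n\nu$ is log-concave. A compact set
$K\subset W$ is the decreasing intersection of the sets $\pi_n^{-1}(\pi_nK)$, so
$\nu$ is log-concave. Under the moment hypothesis we have $\gamma_\nu=\mu$. The
claims now follow from Theorem \ref{dicho} and (\ref{jensen}).
\qed

\remark
Absolute continuity cannot be improved to equivalence in Theorem \ref{dicho}, as
one sees by conditioning $\mu$ on a half-space. Nor can $\mu$ be replaced by an
arbitrary log-concave measure: consider the uniform laws on two partially
overlapping intervals.

\paragraph{Example:}
Let $\xi$ be a $W$-valued signal with a log-concave law, independent of the
noise $w$. The law of $w+\xi$ is log-concave. Hence either one observation
detects the signal without error, or the likelihood ratio exists and belongs to
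$L\log L(\mu)$. It is not assumed that $\xi$ takes its values in $H$.

\section{Applications to convex bodies and to the log-likelihood}
The isotropic constant of a convex body $K\subset\R^n$ is
$L_K=(\det A)^{1/2n}|K|^{-1/n}$, where $|K|$ is the volume and $A$ is the
covariance of the uniform probability $\nu_K$ on $K$. The slicing theorem says
that $L_K$ is bounded. Theorem \ref{main} shows that it is also continuous,
uniformly in the dimension:

\begin{thm}\label{bodies}
There is a universal $C'$ such that, for any convex bodies $K,M\subset\R^n$,
$$
|L_K-L_M|\le C'\left(\frac1n\log\frac{\sqrt{|K|\,|M|}}{|K\cap M|}\right)^{1/2}.
$$
In particular $|L_K-L_M|\le C'\sqrt{\log d(K,M)}$, where $d$ is the Banach-Mazur
distance.
\end{thm}
\proof
We have $D(\nu_K)=n\log(\sqrt{2\pi e}\,L_K)$ and
$B(\nu_K,\nu_M)=\log(\sqrt{|K||M|}/|K\cap M|)$. By (\ref{slicing}), the numbers
$\sqrt{D(\nu_K)/n}$ lie in a fixed bounded interval, on which $t\mapsto e^{t^2}$
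is Lipschitz. Hence the first claim follows from (\ref{lip}). If $d(K,M)<r$, then
after an affine transformation of $M$ we have $K\subset M$ and $|M|\le r^n|K|$,
and this gives the second.
\qed

\remark
Klartag \cite{Kl} has shown that every convex body is within Banach-Mazur
distance two of a body whose isotropic constant is bounded by a universal
number. The second inequality of Theorem \ref{bodies} is therefore at least as
strong as the slicing theorem.
\medskip

Bobkov and Madiman \cite{BM2} have proved that the potential $V$ of a
log-concave probability $\nu=e^{-V}dx$ on $\R^n$ has variance of order at most
$n$. The sharp bound is $\Var_\nu V\le n$ (cf.\ \cite{FMW}). The infinitesimal
form of (\ref{lip}) is a counterpart of this result in which the dimension does
not appear:

\begin{thm}
Let $\nu$ be a non-degenerate log-concave probability on $\R^n$, or a
log-concave probability on $W$ which is not singular to $\mu$. Then
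\begin{equation}\label{varent}
\Var_\nu\left(\log\frac{d\nu}{d\gamma_\nu}\right)
\le\frac{C^2}2\,\Ent(\nu|\gamma_\nu)\,.
\end{equation}
\end{thm}
\proof
Consider first $\R^n$. Let $\ell=\log(d\nu/d\gamma_\nu)$, $v=\Var_\nu\ell$ and
$\psi(t)=\log\int e^{-t\ell}d\nu$. The function $\ell$ is bounded above by a
quadratic polynomial and $\int e^{-\ell}d\nu\le1$. Hence $\psi$ is of class $C^2$
on $[0,1)$, with $\psi(0)=0$ and $\psi''(0)=v$.

The probability $d\nu_t=e^{-t\ell-\psi(t)}d\nu$ is a normalized geometric mean
of $\nu$ and $\gamma_\nu$, so it is log-concave. As $t\to0$,
\begin{align*}
D(\nu_t)\le\Ent(\nu_t|\gamma_\nu)&=-(1-t)\psi'(t)-\psi(t)=D(\nu)-tv+o(t)\,,\\
B(\nu,\nu_t)&=\tfrac12\psi(t)-\psi(t/2)=\tfrac18t^2v+o(t^2)\,.
\end{align*}
By (\ref{lip}), $D(\nu)-D(\nu_t)\le2C\sqrt{D(\nu)B(\nu,\nu_t)}$. Dividing by $t$
and letting $t\to0$, we get $v\le C\sqrt{D(\nu)v/2}$, which is (\ref{varent}).

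On $W$, the densities of $\nu$ with respect to $\gamma_\nu$ on $V_n$ converge
$\nu$-almost surely to $d\nu/d\gamma_\nu$. The $\nu$-expectations of their
logarithms converge to $\Ent(\nu|\gamma_\nu)$, and Fatou's lemma completes the
proof.
\qed

\remark
If $\nu$ is centered with covariance $I$ on $\R^n$, then $\ell=\frac12|x|^2-V$
up to a constant. Since $\Var_\nu V$ and $D(\nu)$ are of order at most $n$,
(\ref{varent}) recovers the thin shell theorem of \cite{KL2}, according to which
$\Var_\nu|x|^2$ is of order at most $n$.

\end{document}
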